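\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{exmpl}[thm]{Example}

\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Amitsur's Theorem in Every Degree\\ and Total Linkage of Symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an arbitrary field $F$ and $n\geq 1$, we prove that a class in $H^{n+1}(F,\Q/\Z(n))$ which is split by every splitting field of a class $\omega$ is a multiple of $\omega$. The case $n=1$ is Amitsur's theorem on central simple algebras. The main work is in characteristic $p$. There we show that every subgroup of the Kato--Milne group $H_p^{n+1}(F)$ is the kernel of the restriction to some field extension, and that for the subgroup generated by a symbol one can take the function field of an explicit hypersurface of degree $p$. We deduce that $H_p^{n+1}(F)$ embeds in a group $H_p^{n+1}(E)$ whose nonzero elements are totally linked symbols. This answers a question of Chapman and Dolphin for all $p$.
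\end{abstract}

\section{Introduction}

Splitting fields are a basic tool for comparing central simple algebras, Pfister forms and cohomology classes. For a field $F$ and $n\geq1$, write $H^{n+1}(F)$ for $H^{n+1}(F,\Q/\Z(n))$. A field extension $E/F$ splits a class $\omega$ if $\omega_E=0$. The group $H^2(F)$ is the Brauer group, and $(n+1)$-fold quadratic Pfister forms are classified by the symbols in the $2$-torsion of $H^{n+1}(F)$. If $\chr(F)=p$, the $p$-torsion of $H^{n+1}(F)$ is the Kato--Milne group $H_p^{n+1}(F)$. Two symbols are totally $m$-linked if they have the same factors of degree $m$. Our starting point is the contrast between two facts:
\begin{itemize}
\item If every splitting field of a Brauer class $\omega$ splits a Brauer class $\eta$, then $\eta$ is a multiple of $\omega$. This is Amitsur's theorem \cite{Amitsur}.
\item Subfields and factors carry much less information. Division algebras generating different subgroups of the Brauer group can have the same maximal subfields \cite{GS,Tikhonov}, and non-isometric Pfister forms can have the same proper factors \cite{CDL,CD}.
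\end{itemize}
Each fact suggests a question. The second one is \cite[Question 4.8]{CD}.

\begin{ques}\label{QA}
Let $\omega,\eta\in H^{n+1}(F)$. If every splitting field of $\omega$ splits $\eta$, must $\eta$ be a multiple of $\omega$?
\end{ques}

\begin{ques}\label{QL}
Let $\chr(F)=p$. Can two distinct nonzero separably $n$-linked symbols in $H_p^{n+1}(F)$ be made totally $n$-linked, separably or inseparably, by a field extension that keeps them distinct and nonzero?
\end{ques}

Question \ref{QA} has a positive answer when $\omega$ is a symbol of prime order $\ell\neq\chr(F)$. This is due to Orlov, Vishik and Voevodsky \cite{OVV} for $\ell=2$ and to Merkurjev and Suslin \cite{MS} in general (see also \cite{WZ}). For arbitrary classes of order $2$, a positive answer can be extracted from Knebusch's generic splitting tower \cite{Knebusch}, using \cite{OVV} or, in characteristic $2$, the work of Aravire and Baeza \cite{AB}. This route is not available at odd primes. To our knowledge the question was open in arbitrary degree for classes of odd order, and in odd characteristic $p$ it was open even for symbols in $H_p^{n+1}(F)$. Related results in characteristic $p$ are the degree $p$ forms attached to symbols in \cite{CM}, the kernels of Milnor $K$-groups computed in \cite{Scully}, and the norm theorem of \cite{LM}.

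We give positive answers to both questions:
\begin{itemize}
\item Over any field and in any degree, a class which is split by all common splitting fields of $\omega_1,\dots,\omega_k$ lies in the subgroup they generate (Theorem \ref{main}).
\item If $\chr(F)=p$, every subgroup of $H_p^{n+1}(F)$ is the kernel of a restriction map. The subgroup generated by a nonzero symbol $x\,\frac{da_1}{a_1}\wedge\dots\wedge\frac{da_n}{a_n}$ is the kernel of the restriction to the function field of the hypersurface
\[
\sum_{\theta\in\{0,\dots,p-1\}^n}a_1^{\theta_1}\cdots a_n^{\theta_n}\,v_\theta^p-v_0=x
\]
(Theorem \ref{kernel} and Corollary \ref{subgroups}). Like Rost's norm varieties, this hypersurface has dimension $p^n-1$.
\item If $\chr(F)=p$, there is an extension $E/F$ which splits no nonzero class of $H_p^{n+1}(F)$, and for which all nonzero classes of $H_p^{n+1}(E)$ are totally $m$-linked symbols, in both senses and for all $m\leq n$ (Theorem \ref{linkage}).
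\end{itemize}

The proof in characteristic $p$ has two main steps. In Section \ref{SecRed} we run Kato's lemma on logarithmic forms in a family, and thereby turn any class into a symbol without splitting anything. In Section \ref{SecKer} we prove a congruence for the degrees of rational maps between the hypersurfaces above, and compare it with Rost's degree formula. For torsion prime to the characteristic, Section \ref{SecAll} reduces the problem to the theorem of Merkurjev and Suslin. Linkage is treated in Section \ref{SecLink}.

\section{Preliminaries}

\subsection{Galois Cohomology}

A general reference is \cite{GMS}. The $\ell$-primary part of $H^{n+1}(F)$ is $\varinjlim_m H^{n+1}(F,\mu_{\ell^m}^{\otimes n})$ for $\ell\neq\chr(F)$, and $\varinjlim_m H^1(F,W_m\Omega^n_{\log})$ for $\ell=p=\chr(F)$. By \cite{Voevodsky} and \cite{BK}, the $\ell$-torsion is $H^{n+1}(F,\mu_\ell^{\otimes n})$ in the first case and $H_p^{n+1}(F)$ in the second. These groups commute with directed unions of fields. A class split by a separable extension of degree $m$ is killed by $m$. We say that a class \emph{survives} in $E$ if $E$ does not split it. A restriction map which is injective on the $\ell$-torsion is injective on the $\ell$-primary part.

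Let $\ell\neq\chr(F)$. If a geometrically integral $F$-variety $Y$ has a smooth rational point, then all nonzero $\ell$-primary classes survive in $F(Y)$, by specialization. If $\mu_\ell\subseteq F$, we identify the $\ell$-torsion of $H^{n+1}(F)$ with $H^{n+1}(F,\mu_\ell^{\otimes(n+1)})$. This group is generated by the symbols $(a_0)\cup\dots\cup(a_n)$ \cite{Voevodsky}. The next two results are used only in Section \ref{SecAll}.

\begin{thm}[{\cite[Theorem 2.1]{MS}}]\label{MSthm}
Let $\ell\neq\chr(F)$ be a prime and $\sigma\in H^{n+1}(F,\mu_\ell^{\otimes(n+1)})$ a symbol. An element of this group which is split by all splitting fields of $\sigma$ is a multiple of $\sigma$.
\end{thm}

\begin{thm}[{\cite[Theorem 0.1]{DF}}]\label{DFthm}
Let $\ell\neq\chr(F)$, $n\geq1$ and $\omega\in H^{n+1}(F,\mu_\ell^{\otimes n})$. There is a direct system $(Y_i)$ of smooth geometrically integral $F$-varieties such that an infinite field $E\supseteq F$ splits $\omega$ if and only if some $Y_i$ has an $E$-point.
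\end{thm}

\subsection{Kato--Milne Cohomology}

Let $\chr(F)=p$, and write $\dlog b=db/b$. The additive map $\wp:\Omega_F^n\to\Omega_F^n/d\Omega_F^{n-1}$ is determined by
\[
\wp(u\dlog b_1\wedge\dots\wedge\dlog b_n)=(u^p-u)\dlog b_1\wedge\dots\wedge\dlog b_n .
\]
Its cokernel is $H_p^{n+1}(F)$ and its kernel is $\nu_F(n)$. A form is \emph{trivial} if its class in $H_p^{n+1}(F)$ is zero. The symbols of $H_p^{n+1}(F)$ are the classes of the forms $u\dlog b_1\wedge\dots\wedge\dlog b_n$, and those of $\nu_F(n)$ are the forms $\dlog b_1\wedge\dots\wedge\dlog b_n$.

Whenever $\omega=\sigma\wedge\mu$ for symbols $\sigma\in H_p^m(F)$ and $\mu\in\nu_F(m')$, we call $\sigma$ and $\mu$ factors of $\omega$. Following \cite{CD}, two symbols are \emph{totally separably $m$-linked} if their factors in $H_p^m(F)$ coincide, and \emph{totally inseparably $m$-linked} if their factors in $\nu_F(m)$ coincide.

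\subsection{Zero-Cycles}\label{SecCyc}

Call an $F$-scheme of finite type \emph{$p$-anisotropic} if the degrees of all its closed points are divisible by $p$. Specialization of zero-cycles preserves degrees \cite[Section 20.3]{Fulton}. Hence, in a flat projective family over an affine space, the generic fiber is $p$-anisotropic as soon as one fiber is.

Let $W$ be a projective variety of dimension $m$, and let $Z$ be the common zero scheme of sections of line bundles $L_1,\dots,L_m$. Then $c_1(L_1)\cdots c_1(L_m)\cap[W]$ is represented by a zero-cycle supported on $Z$. An isolated point of $Z$ at which $W$ is smooth occurs in this cycle with multiplicity equal to its length in $Z$ \cite[Proposition 14.1]{Fulton}.

We also need Steenrod operations at the characteristic. Let $w$ be the multiplicative characteristic class with $w(L)=1+c_1(L)^{p-1}$ for line bundles $L$.

\begin{thm}[\cite{Primozic}]\label{Steenrod}
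For smooth projective varieties $M$ over a field of characteristic $p$, there are ring endomorphisms $P$ of $\CH(M)/p$ such that $P(h)=h+h^p$ for divisor classes $h$, and such that the operations $\alpha\mapsto w(T_M)^{-1}P(\alpha)$ commute with push-forward.
\end{thm}

\section{Leading Terms of Differential Forms}\label{SecLead}

Throughout Sections \ref{SecLead}--\ref{SecKer}, $F$ has characteristic $p$ and $n\geq1$. The material of this section is essentially Kato's (see \cite{Kato} and \cite[Section 2]{BK}). We give proofs because Section \ref{SecRed} relies on their details.

Fix $a_1,\dots,a_r\in F$ which are $p$-independent. This means that the monomials $a^\theta$, $\theta\in\{0,\dots,p-1\}^r$, are linearly independent over $F^p$. They remain so over any separable extension, and the notation below is also used over such extensions. Put $F_j=F^p(a_1,\dots,a_j)$, and let $\partial_j$ be the derivation $a_j\,\partial/\partial a_j$ of $F_r$ over $F^p$. For $\theta\neq0$, let $\tp(\theta)$ be the largest $i$ with $\theta_i\neq0$.

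For $I\subseteq\{1,\dots,r\}$, let $M_I$ be the $F^p$-span of the $a^\theta$ with $\theta\neq0$ and $\tp(\theta)\in I$. Let $V_I$ be the space of vectors $\gamma=(\gamma_\theta)$ indexed by these $\theta$ and by $\theta=0$. Put
\[
Q(\gamma)=\sum_\theta a^\theta\gamma_\theta^p,\qquad \Phi(\gamma)=Q(\gamma)-\gamma_0,\qquad S_I(F)=\Phi(V_I(F))=\wp(F)+M_I .
\]
The form $Q$ has no nontrivial zero over a separable extension, so the projective scheme $Q=0$ is $p$-anisotropic. Over an algebraic closure, $Q$ is the $p$-th power of a linear form. Thus for $I\neq\emptyset$ each hypersurface $\Phi=x$ is geometrically an affine space.

\begin{lem}\label{descent}
Let $E/F$ be a finite extension of degree prime to $p$, or the function field of a geometrically integral variety with a smooth rational point. Then $F\cap S_I(E)=S_I(F)$.
\end{lem}

\begin{proof}
Let $z=\Phi(\gamma)$ with $z\in F$ and $\gamma\in V_I(E)$. In the first case, apply the trace, which commutes with $\Phi$. In the second case, $E$ has a valuation which is trivial on $F$ and has residue field $F$. Let $\delta$ be the least value of a coordinate of $\gamma$. By $p$-independence, $Q(\gamma)$ has value $p\delta$. As $Q(\gamma)=\gamma_0+z$, this forces $\delta\geq0$, and we can reduce the equation to the residue field.
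\end{proof}

Let $\pi_j:F_r\to F_{j-1}$ be the $F_{j-1}$-linear projection which kills the $a^\theta$ with $\tp(\theta)\geq j$.

\begin{lem}\label{step}
Let $j\in J$, $u\in F$ and $g\in u^p+M_J$. Suppose that $b\in F_j\setminus F_{j-1}$ satisfies
\begin{equation}\label{Katoeq}
\pi_j(b^ig)=0\qquad(1\leq i\leq p-1).
\end{equation}
Put $c=\partial_jb/b$. Then $c\neq0$ and $g/c\in(u/c)^p+M_{J\setminus\{j\}}$.
\end{lem}

\begin{proof}
Let $J^-$ and $J^+$ be the sets of elements of $J$ below and above $j$. Write $g=g'+g''$ with $g'\in F_j$ and $g''\in M_{J^+}$. The space $M_{J^+}$ is an $F_j$-subspace of $\ker\pi_j$. Hence $g'$ is orthogonal to $b,\dots,b^{p-1}$ for the nondegenerate $F_{j-1}$-bilinear form $\pi_j(st)$ on $F_j$. So is the nonzero element $c$, because $b^ic=\partial_j(b^i)/i$. Therefore $g'=\lambda c$ with $\lambda\in F_{j-1}$.

On $F_j$ we have $\partial_j^p=\partial_j$ and $\pi_j=1-\partial_j^{p-1}$. Jacobson's formula for the $p$-th power of the operator $\partial_j+c=b^{-1}\partial_jb$ gives $\partial_j^{p-1}(c)+c^p=c$, that is, $\pi_j(c)=c^p$. Thus $\lambda c^p=\pi_j(g)\in u^p+M_{J^-}$. It follows that $g/c=\lambda+g''/c$ lies in $(u/c)^p+M_{J^-}+M_{J^+}$.
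\end{proof}

We shall solve \eqref{Katoeq} with $b=Q(\beta)$, $\beta\in V_{\{j\}}$. Write $g=Q(\gamma)$ with $\gamma\in V_J$. Multiplying out,
\begin{equation}\label{fdef}
\pi_j\bigl(Q(\beta)^iQ(\gamma)\bigr)=\sum_\theta a^\theta f_{i,\theta}(\beta,\gamma)^p ,
\end{equation}
where $\theta$ runs over the exponents supported on $\{1,\dots,j-1\}$, and $f_{i,\theta}$ is a polynomial over $F$ of bidegree $(i,1)$. So \eqref{Katoeq} amounts to the equations $f_{i,\theta}=0$. Their number is $(p-1)p^{j-1}$, which is the dimension of $\PP(V_{\{j\}})$.

For $I=\{i_1<\dots<i_n\}$ put $e_I=\dlog a_{i_1}\wedge\dots\wedge\dlog a_{i_n}$. We order the sets $I$ by the number $\sum_{i\in I}2^i$. A \emph{form in $a$} is an $F$-linear combination of the $e_I$. If it is nonzero, it has a leading term $ze_I$. Any $n$-form becomes a form in $a$ once we append finitely many elements of a $p$-basis to the list $a$, and appending does not change the groups $M_I$ and $S_I(F)$.

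\begin{prop}\label{lead}
\begin{enumerate}
\item[(a)] If $z\in S_I(F)$, then $ze_I$ is congruent, modulo trivial forms, to a combination of the $e_J$ with $J<I$.
\item[(b)] If a form in $a$ with leading term $ze_I$ is trivial, then $z\in S_I(F)$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) If $\tp(\theta)=i\in I$ and $y\in F^\times$, then $d(y^pa^\theta e_{I\setminus\{i\}})$ has leading term $\pm\theta_iy^pa^\theta e_I$.

(b) First consider an exact form in $a$ with no terms above an index $J$. We claim that its coefficient at $J$ lies in $M_J$. After appending, the form is $\sum_{\theta\neq0}a^\theta\rho_\theta$, where $\rho_\theta=\dlog a^\theta\wedge\zeta_\theta$ and $\zeta_\theta$ is a form in $a$ with coefficients in $F^p$. By $p$-independence, no $\rho_\theta$ has a term above $J$. Suppose $\tp(\theta)=i\notin J$. Then the coefficient of $\dlog a^\theta\wedge\rho_\theta=0$ at $J\cup\{i\}$ is $\pm\theta_i$ times the coefficient of $\rho_\theta$ at $J$. So the latter vanishes, which proves the claim.

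Now write the given form as $\sum_J(u_J^p-u_J)e_J+d\zeta$. If $u_J=0$ for all $J>I$, the claim gives $z\in S_I(F)$. Otherwise let $J>I$ be the largest index with $u=u_J\neq0$. By the claim, $u\in u^p+M_J$.

Take $j\in J$ and $g=u$. The equations $f_{i,\theta}=0$ on $\PP(V_{\{j\}})$ have degrees less than $p$. By Section \ref{SecCyc}, they have a solution over an extension of degree prime to $p$, and Lemma \ref{descent} allows us to pass to that extension. The resulting $b\neq0$ is not in $F_{j-1}$, because $\pi_j(u)\neq0$. By Lemma \ref{step} we may repeat the argument with $u/c$ and $J\setminus\{j\}$. In the end
\[
u=\varepsilon\prod_{j\in J}\partial_jb_j/b_j\qquad\text{with }\varepsilon\in\Fp^\times\text{ and }b_j\in F_j^\times .
\]
The form $\mu=\varepsilon\bigwedge_{j\in J}\dlog b_j$ has leading term $ue_J$, and $\wp(\mu)=0$. Subtracting the coefficients of $\mu$ from the $u_{J'}$ and changing $\zeta$, we lower $J$. We conclude by induction.
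\end{proof}

By part (a), every nonzero class is represented, after appending, by a form in $a$ whose leading term $ze_I$ has $z\notin S_I(F)$. We call such a form \emph{reduced}. Part (b) and Lemma \ref{descent} give:

\begin{cor}\label{spec}
If a geometrically integral $F$-variety $Y$ has a smooth rational point, then $H_p^{n+1}(F)\to H_p^{n+1}(F(Y))$ is injective.
\end{cor}

\section{Reduction to Symbols in $H_p^{n+1}(F)$}\label{SecRed}

Our aim here is to make $a_1,\dots,a_r$ generically $p$-dependent, and to show that this splits no nonzero class of $H_p^{n+1}(F)$ when $r>n$. The key point is that \eqref{Katoeq} can still be solved when $g$ is a rational function of $b$.

\begin{prop}\label{family}
Let $j\notin I$, $J=I\cup\{j\}$ and $z\in F$. Let $K=F(y_\theta:\tp(\theta)=j)$ be a rational function field, and put $b=1+\sum_\theta a^\theta y_\theta^p$. If $z\,\partial_jb/b\in S_J(K)$, then $z\in S_I(F)$.
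\end{prop}

\begin{proof}
The field $K$ is the function field of $\PP(V_{\{j\}})=\PP^m$, where $m=(p-1)p^{j-1}$. Choose $\gamma\in V_J(K)$ with $\Phi(\gamma)=z\,\partial_jb/b$. Let
\[
W\subseteq\PP(V_{\{j\}})\times\PP(V_J\oplus F)
\]
be the closure of the graph of $\gamma$, and write its points as $([\beta],[\gamma:t])$. Put $\beta'=(\theta_j\beta_\theta)_\theta$, so that $\partial_jQ(\beta)=Q(\beta')$. On $W$ we have
\begin{equation}\label{onW}
Q(\beta)\bigl(Q(\gamma)-\gamma_0t^{p-1}\bigr)=z\,Q(\beta')\,t^p .
\end{equation}

Let $o\in\PP^m$ be the point where only $\beta_0$ is nonzero. We first arrange that $(o,[0:1])\notin W$. The group $G=\{\Phi=0\}\subseteq V_J$ is smooth and geometrically integral, of dimension at least $m$. By Lemma \ref{descent} it suffices to prove the proposition over $F(G)$. Over this field we may subtract the generic point $\gamma^*$ of $G$ from $\gamma$. The fiber of the original $W$ over $o$ is defined over $F$ and has dimension less than $m$, so it does not contain $[\gamma^*:1]$. Hence the new $W$ misses $(o,[0:1])$.

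Let $h_1,h_2$ be the hyperplane classes of the two factors. By \eqref{onW}, $Q(\beta)Q(\gamma)$ vanishes on the divisor $t=0$ of $W$, so this divisor is $p$-anisotropic. Therefore every intersection number on $W$ which involves $h_2$ is divisible by $p$. Also $\deg h_1^m=1$, since $W\to\PP^m$ is birational. The common zero scheme on $W$ of the $m$ polynomials $f_{i,\theta}$ from \eqref{fdef} thus carries a zero-cycle of degree
\[
\deg\prod_{i=1}^{p-1}(ih_1+h_2)^{p^{j-1}}\equiv\bigl((p-1)!\bigr)^{p^{j-1}}\not\equiv0\pmod p .
\]
So it has a point over an extension $E$ of degree prime to $p$. There $t\neq0$, and we take $t=1$.

At this point put $\bar b=Q(\beta)\neq0$, $g=Q(\gamma)$, $u=\gamma_0$ and $c=\partial_j\bar b/\bar b$. Then $\bar b$ and $g$ satisfy \eqref{Katoeq}, and \eqref{onW} says that $g-u=zc$. Suppose that $\bar b\in E_{j-1}$. Then $[\beta]=o$, $g=u$ and $\pi_j(g)=0$. The last equation forces $u=0$, so $g=0$ and $\gamma=0$. This is the point we excluded. Hence Lemma \ref{step} applies, and
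\[
z=g/c-u/c\in(u/c)^p-u/c+M_I\subseteq S_I(E).
\]
Lemma \ref{descent} gives $z\in S_I(F)$.
\end{proof}

\begin{lem}\label{insep}
Let $K$ be a field of characteristic $p$ and $b\in K\setminus K^p$. If $L=K(b^{1/p})$ splits $\eta\in H_p^{n+1}(K)$, then $\eta\wedge\dlog b=0$ in $H_p^{n+2}(K)$.
\end{lem}

\begin{proof}
Choose $c=(c_1,\dots,c_s)$ such that $b,c_1,\dots,c_s$ are $p$-independent in $K$ and $\eta$ is represented, modulo $db$, by a form $\eta_0$ in $c$. Since $L^p=K^p(b)$, the list $c$ is $p$-independent in $L$, and $\eta_0$ is trivial over $L$. Suppose $\eta_0\neq0$, with leading term $ze_I$. Proposition \ref{lead}(b) gives
\[
z=u^p-u+\sum_{\tp(\theta)\in I}t_\theta c^\theta\qquad\text{with }u\in L\text{ and }t_\theta\in K^p(b).
\]
This equation shows that $u\in K$. As $dt_\theta\in K\,db$, the proof of Proposition \ref{lead}(a) is valid over $K$ modulo $db$. So we can lower the leading index of $\eta_0$. By induction, $\eta$ is represented by a multiple of $db$.
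\end{proof}

\begin{thm}\label{reduction}
Let $\omega_1,\dots,\omega_k\in H_p^{n+1}(F)$. There is an extension $E/F$ such that $H_p^{n+1}(F)\to H_p^{n+1}(E)$ is injective and
\[
(\omega_i)_E=x_i\dlog c_1\wedge\dots\wedge\dlog c_n\qquad(1\leq i\leq k)
\]
for some $x_1,\dots,x_k\in E$ and $c_1,\dots,c_n\in E^\times$.
\end{thm}

\begin{proof}
Represent the $\omega_i$ by forms in $p$-independent elements $a_1,\dots,a_r$. We use induction on $r$, the case $r\leq n$ being clear. Suppose $r>n$. Adjoin indeterminates $y_\theta$ for all $\theta\in\{0,\dots,p-1\}^r$, and put
\[
K=F(y),\qquad b=\sum_\theta a^\theta y_\theta^p,\qquad L=K(b^{1/p}).
\]
The elements $a_1,\dots,a_r$ are $p$-dependent in $L$, so over $L$ the $\omega_i$ are forms in a shorter list. It remains to show that $H_p^{n+1}(F)\to H_p^{n+1}(L)$ is injective.

Suppose that $L$ splits a class $\eta\neq0$. Append elements to $a$ if necessary, and choose a reduced form for $\eta$ with leading term $ze_I$. Since $|I|=n<r$, there is $j\leq r$ with $j\notin I$. Let $K'=F(y')$ and $b'$ be the field and the element of Proposition \ref{family} for this $j$, formed with new indeterminates.

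By Lemma \ref{insep}, $\eta\wedge\dlog b=0$ over $K$. Now $bb'=\sum_\theta a^\theta\tilde y_\theta^p$, where $\tilde y$ is obtained from $y$ by an invertible $K'$-linear substitution, namely multiplication by $b'^{1/p}$ in $K'(a_1^{1/p},\dots,a_r^{1/p})$. So there is an $F$-embedding $K\to K'(y)$ which sends $b$ to $bb'$. Hence both $\eta\wedge\dlog b$ and $\eta\wedge\dlog(bb')$ vanish over $K'(y)$. Subtracting and using Corollary \ref{spec}, we get $\eta\wedge\dlog b'=0$ over $K'$.

The form $\eta\wedge\dlog b'$ has leading term $\pm z(\partial_jb'/b')e_{I\cup\{j\}}$. Propositions \ref{lead}(b) and \ref{family} now give $z\in S_I(F)$, a contradiction.
\end{proof}

\section{Splitting Fields of Classes in $H_p^{n+1}(F)$}\label{SecKer}

We now take $r=n$, and write $V=V_{\{1,\dots,n\}}$, $e=e_{\{1,\dots,n\}}$ and $d=p^n-1$. For $x\in F$, let $X_x\subseteq V$ be the hypersurface $\Phi(v)=x$. It is smooth and geometrically integral of dimension $d$. By Proposition \ref{lead}, if $a_1,\dots,a_n$ remain $p$-independent in $E$, then $E$ splits $xe$ if and only if $X_x(E)\neq\emptyset$. The degree of a rational map between two such hypersurfaces is taken to be $0$ when the map is not dominant.

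The first lemma is an instance of Rost's degree formula, and we follow Merkurjev's method \cite{Merkurjev}. An extra step is needed because the projective closure of $X_x$ can be singular.

\begin{lem}\label{degree}
If neither $X_x$ nor $X_z$ has a rational point, then every rational map $f:X_x\dashrightarrow X_z$ satisfies $\deg f\equiv1\pmod p$.
\end{lem}

\begin{proof}
The closure $\bar X_x\subseteq\PP^{d+1}$ is defined by $N(v,t)=Q(v)-v_0t^{p-1}-xt^p$. It is $p$-anisotropic, by Lemma \ref{descent} for $t\neq0$ and by $p$-independence for $t=0$. Put $k=d+1$, take new variables $s_1,\dots,s_k$, and consider the hypersurface
\[
M_x:\quad N(v,t)+\sum_\mu c_\mu\,\mu=0\qquad\text{in }\PP^{d+k+1}.
\]
Here $\mu$ runs over the monomials of degree $p$ in $v,t,s$ which are divisible by some $s_i$, and the $c_\mu$ are indeterminates over $F$.

The hypersurface $M_x$ is smooth. Indeed, being singular at a given point with $s\neq0$ imposes $d+k+2$ independent affine conditions on the $c_\mu$. The points with $s=0$ form the $d$-dimensional variety $\bar X_x$, and being singular at one of them imposes at least $k>d$ conditions.

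It is also $p$-anisotropic. By specialization, it suffices to show that $N+\sum_ic_is_i^p$ has no nontrivial zero over an extension $E$ of $F(c_1,\dots,c_k)$ of degree prime to $p$. The $(c_1,\dots,c_k)$-adic valuation has value group $\Z^k$ and residue field $F$. It has an extension to $E$, with value group $\Gamma$ say, whose ramification index and residue degree are prime to $p$. The form $N$ has no nontrivial zero over the residue field. So at a nonzero vector over $E$ it takes a nonzero value, with valuation in $p\Gamma$. The valuations of the nonzero terms $c_is_i^p$ lie in distinct nonzero classes modulo $p\Gamma$. No cancellation is possible, which proves the assertion.

Construct $M_z$ in the same way, and extend scalars by both sets of indeterminates. This changes neither $\deg f$ nor $p$-anisotropy. For a smooth projective $p$-anisotropic variety $M$ and $\alpha\in\CH_d(M)/p$, let $\sigma(\alpha)\in p\Z/p^2\Z$ be the degree of the zero-dimensional component of $w(T_M)^{-1}P(\alpha)$. By Theorem \ref{Steenrod}, $\sigma$ is additive and compatible with push-forward. Applying this to the closure of the graph of $f$ in $M_x\times M_z$, we obtain
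\[
\sigma([\bar X_x])=\deg f\cdot\sigma([\bar X_z]).
\]
If $h$ is the hyperplane class of $M_x$, then $[\bar X_x]=h^k$ and $w(T_{M_x})=(1+h^{p-1})^{d+k+2}$ modulo $p$. Since $h^{d+k+1}=0$,
\[
w(T_{M_x})^{-1}P(h^k)=h^k(1+h^{p-1})^{-p^n-1}=h^k(1+h^{p-1})^{-1}.
\]
As $\deg h^{d+k}=p$, we get $\sigma([\bar X_x])=(-1)^{d/(p-1)}p\neq0$. The same computation applies to $\bar X_z$, and the lemma follows.
\end{proof}

Because $\Phi$ is additive, a rational map $f:X_x\dashrightarrow X_z$ gives rise to rational maps
\[
f_j:X_x\dashrightarrow X_{z-jx},\qquad f_j(v)=f(v)-jv\qquad(j\in\Fp).
\]

\begin{lem}\label{sum}
For every rational map $f:X_x\dashrightarrow X_z$ we have
\[
\sum_{j\in\Fp}\deg f_j\equiv-1\pmod p.
\]
\end{lem}

\begin{proof}
Let $W\subseteq\PP(V\oplus V\oplus F)$ be the closure of the graph of $f$, with points $[v:v':t]$. Let $K$ be the function field of $X_x\times X_z$, with generic point $(\xi,\xi')$. Put $u=v-t\xi$ and $u'=v'-t\xi'$. Since $\dim W=d<2d$, the point $[\xi:\xi':1]$ is not on $W_K$. Thus $(u,u')$ vanishes nowhere on $W_K$, and the closed set
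\[
A=\{Q(u)=Q(u')=0\}\subseteq W_K\times\PP^1
\]
is $p$-anisotropic over $K$. It contains the locus $t=0$.

Let $Z\subseteq W_K\times\PP^1$ be the scheme defined by $s_0u'=s_1u$, where $[s_0:s_1]$ are the coordinates of $\PP^1$. These are $p^n$ equations of bidegree $(1,1)$ on a variety of dimension $p^n$. So $Z$ carries a zero-cycle of degree $p^n\deg W$, which is divisible by $p$.

We compute $Z\setminus A$. There we may take $t=1$, so that $Q(u)=u_0$ and $Q(u')=u'_0$. On the chart $[s_0:s_1]=[1:s]$ we have $u'=su$, and hence $Q(u')=s^pQ(u)$. It follows that $u_0=Q(u)$ is invertible on $Z\setminus A$, and that $s^pu_0=su_0$. Therefore $s^p=s$ holds on the scheme $Z\setminus A$. The other chart is symmetric. So $Z\setminus A$ is the disjoint union of its fibers over the $p+1$ points of $\PP^1(\Fp)$.

On $t=1$, the fiber of $Z$ over $s=j$ is given by $v'-jv=\xi'-j\xi$. The right-hand side is a generic point of $X_{z-jx}$. This fiber is therefore finite of degree $\deg f_j$, and it lies over the generic point of $W$, where $W$ is smooth. Likewise, the fiber over $s=\infty$ is given by $v=\xi$, has degree $1$, and lies in the smooth locus. Removing the points of $A$ does not change these degrees modulo $p$, and the part of the zero-cycle supported on $A$ has degree divisible by $p$. By Section \ref{SecCyc}, $1+\sum_j\deg f_j\equiv0\pmod p$.
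\end{proof}

\begin{prop}\label{sameslots}
If $F(X_x)$ splits $ze$, then the class of $ze$ is a multiple of the class of $xe$.
\end{prop}

\begin{proof}
If $X_x$ has a rational point, then $ze$ is trivial by Corollary \ref{spec}. Suppose it has none. The hypothesis provides a rational map $f:X_x\dashrightarrow X_z$. If no $X_{z-jx}$ had a rational point, Lemma \ref{degree} would give $\sum_j\deg f_j\equiv0\pmod p$, contrary to Lemma \ref{sum}. So $(z-jx)e$ is trivial for some $j\in\Fp$.
\end{proof}

\begin{thm}\label{kernel}
Let $\chr(F)=p$ and $\omega\in H_p^{n+1}(F)$. There is an extension $E/F$ such that the $p$-primary classes of $H^{n+1}(F)$ split by $E$ are exactly the multiples of $\omega$. If $\omega$ is a nonzero symbol $x\dlog a_1\wedge\dots\wedge\dlog a_n$, one can take $E=F(X_x)$.
\end{thm}

\begin{proof}
By Theorem \ref{reduction} it suffices to prove the second statement. The $a_i$ are $p$-independent in every field in which $\omega$ survives, in particular in $F$, and $F(X_x)$ splits $\omega$. Let $\eta$ be a $p$-primary class split by $F(X_x)$. The variety $X_x$ has a point over the extension $F(\wp^{-1}(x))$ of degree $p$. By Corollary \ref{spec} this extension splits $\eta$, so $\eta\in H_p^{n+1}(F)$.

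Apply Theorem \ref{reduction} to $\omega$ and $\eta$. We obtain a field $F'$ such that $H_p^{n+1}(F)\to H_p^{n+1}(F')$ is injective, and over which $\omega=x'e'$ and $\eta=z'e'$ with $e'=\dlog c_1\wedge\dots\wedge\dlog c_n$. Let $X'$ be the hypersurface over $F'$ attached to $x'e'$, and put $L=F'(X')$. The $a_i$ are $p$-independent in $F'$, hence in $L$, and $L$ splits $\omega$. So $X_x$ has an $L$-point. Since $L(X_x)$ splits $\eta$, Corollary \ref{spec} shows that $L$ splits $\eta$. By Proposition \ref{sameslots}, $\eta$ is a multiple of $\omega$ over $F'$, and therefore over $F$.
\end{proof}

\begin{cor}\label{subgroups}
Every subgroup $B$ of $H_p^{n+1}(F)$ is the kernel of $H_p^{n+1}(F)\to H_p^{n+1}(E)$ for some extension $E/F$.
\end{cor}

\begin{proof}
Well-order $B$ and split its elements one at a time by Theorem \ref{kernel}, taking unions at limit stages. At every stage the kernel is contained in $B$.
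\end{proof}

\section{Splitting Fields of Classes in $H^{n+1}(F)$}\label{SecAll}

The field $F$ is now arbitrary. For a prime $\ell\neq\chr(F)$ we need a different way to turn a class into a symbol. We shall shrink the whole $\ell$-torsion to a space of dimension at most $2$, and then use the following fact from linear algebra.

\begin{lem}\label{multi}
Let $f:U^m\to U'$ be a multilinear map of vector spaces whose values span $U'$. If $\dim U'\leq2$, then $f$ is surjective.
\end{lem}

\begin{proof}
We use induction on $m$, and may assume that $m\geq2$ and $\dim U'=2$. For $x\in U$, let $f_x:U^{\otimes(m-1)}\to U'$ be the linear map obtained by fixing the last argument. If some $f_x$ has rank $2$, the induction hypothesis applies to it. Otherwise there are $x,x'$ with $f_x=\lambda\cdot v$ and $f_{x'}=\lambda'\cdot v'$, where $v,v'$ is a basis of $U'$ and $\lambda,\lambda'$ are nonzero linear forms. As $f_{x+x'}$ has rank at most $1$, the forms $\lambda$ and $\lambda'$ are proportional. Choose a pure tensor $\tau$ with $\lambda(\tau)\neq0$. Then the linear map $f(\tau,\cdot)$ is surjective.
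\end{proof}

\begin{lem}\label{amalgam}
Let $\omega\in H^{n+1}(F)$ have prime order $\ell\neq\chr(F)$. If each of the $\ell$-primary classes $\eta_1,\dots,\eta_k$ survives in some splitting field of $\omega$, then there is a splitting field of $\omega$ in which they all survive.
\end{lem}

\begin{proof}
Let $\eta_i$ survive in the splitting field $E_i$. Replacing $E_i$ by $E_i(t)$, we may assume that it is infinite. Some member $Y$ of the direct system in Theorem \ref{DFthm} has a point over every $E_i$. Then $F(Y)(t)$ splits $\omega$. Each $\eta_i$ survives in $E_i(Y)(t)$, and hence in $F(Y)(t)$.
\end{proof}

\begin{prop}\label{tame}
Let $\omega\in H^{n+1}(F)$ have prime order $\ell\neq\chr(F)$, and assume $\mu_\ell\subseteq F$. Every $\ell$-primary class $\eta\notin\Z\omega$ survives in some splitting field of $\omega$.
\end{prop}

\begin{proof}
Suppose first that $\omega$ is a symbol. If $\ell\eta=0$, use Theorem \ref{MSthm}. If $\ell\eta\neq0$, use a Kummer extension of degree $\ell$ which splits $\omega$.

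In general, let $U'$ be the $\ell$-torsion of the group generated by $\omega$ and $\eta$. Its dimension over $\mathbb{F}_\ell$ is at most $2$. Let $\sigma$ be a symbol which does not lie in $U'$. Then no nonzero element of $U'$ is a multiple of $\sigma$. By Theorem \ref{MSthm} and Lemma \ref{amalgam}, $\sigma$ has a splitting field in which all nonzero elements of $U'$ survive.

Well-order the symbols over $F$, and apply this construction in turn to each one which does not lie in $U'$ over the current field, taking unions at limit stages. Repeat the whole process countably many times. Over the resulting field $E$, the space $U'$ still injects, and it contains every symbol. Since symbols generate the $\ell$-torsion, the values of the multilinear symbol map
\[
(E^\times/E^{\times\ell})^{n+1}\longrightarrow U'
\]
span $U'$. By Lemma \ref{multi}, $\omega_E$ is a symbol. The group generated by $\omega$ and $\eta$ injects into $H^{n+1}(E)$ because its $\ell$-torsion does. Hence $\eta_E\notin\Z\omega_E$, and the first case applies over $E$.
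\end{proof}

\begin{thm}\label{main}
Let $F$ be any field, $n\geq1$, and $\omega_1,\dots,\omega_k,\eta\in H^{n+1}(F,\Q/\Z(n))$. If every field extension which splits all the $\omega_i$ also splits $\eta$, then $\eta$ lies in the subgroup generated by the $\omega_i$. In particular, two classes have the same splitting fields if and only if they generate the same subgroup.
\end{thm}

\begin{proof}
Let $B$ be the finite group generated by the $\omega_i$, and suppose $\eta\notin B$. We must find a field which splits $B$ and in which $\eta$ survives. Choose a prime $\ell$ such that the $\ell$-primary component of $\eta$ is not in $B$. Pass to the fixed field of a Sylow pro-$\ell$ subgroup of the absolute Galois group. This is injective on the $\ell$-primary part and kills the other primary parts. So we may assume that $B$ and $\eta$ are $\ell$-primary, and that $\mu_\ell\subseteq F$ if $\ell\neq\chr(F)$.

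We argue by induction on $|B|$, the case $B=0$ being clear. Take $\omega\in B$ of order $\ell$. None of the finitely many classes $\eta-\beta$, $\beta\in B$, is a multiple of $\omega$. So they all survive in some splitting field $E$ of $\omega$. This follows from Theorem \ref{kernel} if $\ell=\chr(F)$, and from Proposition \ref{tame} and Lemma \ref{amalgam} otherwise. Then $\eta_E\notin B_E$ and $|B_E|<|B|$, so the induction hypothesis applies.
\end{proof}

\section{Totally Linked Symbols}\label{SecLink}

We return to $\chr(F)=p$. By Theorem \ref{main}, a class is determined up to a multiple by its splitting fields. We now show that its proper factors may reveal nothing about it. As in \cite{GS} and \cite{CD}, the field is built as a tower of generic extensions. Theorem \ref{kernel} takes the place of the quadratic form theory used in \cite{CD}.

\begin{lem}\label{factor}
Let $\psi\in H_p^{n+1}(F)$, let $1\leq m\leq n$, and let $\tau$ be a nonzero symbol in $H_p^m(F)$ or in $\nu_F(m)$. There is an extension $E/F$ such that $H_p^{n+1}(F)\to H_p^{n+1}(E)$ is injective and $\psi_E$ is a symbol with $\tau$ as a factor.
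\end{lem}

\begin{proof}
Over a rational function field $K=F(t_0,t_1,\dots,t_n)$, put
\[
\sigma=\begin{cases}
\tau\wedge\dlog t_1\wedge\dots\wedge\dlog t_{n+1-m}&\text{if }\tau\in H_p^m(F),\\
t_0\,\tau\wedge\dlog t_1\wedge\dots\wedge\dlog t_{n-m}&\text{if }\tau\in\nu_F(m).
\end{cases}
\]
We check that $\sigma\neq0$, using Proposition \ref{lead} and Corollary \ref{spec}.

In the first case, write $\tau=xe_I$ with $I=\{1,\dots,m-1\}$ and $x\notin S_I(F)$. Put $a_m=t_1$, and suppose that $x\in S_{I\cup\{m\}}(F(t_1))$. Expand this relation in $F(\!(t_1)\!)$ and take constant terms. This operation is $F$-linear, commutes with $p$-th powers and kills $M_{\{m\}}$. It gives $x\in S_I(F)$, a contradiction. So $\tau\wedge\dlog t_1\neq0$, and we repeat the argument with $t_2,t_3,\dots$.

In the second case, $\sigma=t_0e$, where the $n$ entries of $e$ are $p$-independent elements of $F(t_1,\dots,t_n)$. For $v\in V(K)$, the degree of $\Phi(v)$ in $t_0$ is either nonpositive or divisible by $p$. So $\Phi(v)\neq t_0$, and $\sigma\neq0$.

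Next, $\sigma$ does not come from $F$. If $\sigma=\rho_K$ with $\rho\in H_p^{n+1}(F)$, substitute $t_1t_1'$ for $t_1$ in the first case and $t_0+t_0'$ for $t_0$ in the second, with a new indeterminate. This gives $\rho=2\rho$ over a purely transcendental extension of $F$. Hence $\rho=0$ by Corollary \ref{spec}, a contradiction.

By Theorem \ref{kernel}, there is an extension $E/K$ whose kernel on $H_p^{n+1}(K)$ is generated by $\psi_K-\sigma$. No nonzero multiple of this class comes from $F$. Since $H_p^{n+1}(F)$ injects into $H_p^{n+1}(K)$, it injects into $H_p^{n+1}(E)$.
\end{proof}

\begin{thm}\label{linkage}
Let $\chr(F)=p$ and $n\geq1$. There is an extension $E/F$ with the following properties:
\begin{enumerate}
\item[(a)] $H_p^{n+1}(F)\to H_p^{n+1}(E)$ is injective,
\item[(b)] every element of $H_p^{n+1}(E)$ is a symbol,
\item[(c)] any two nonzero elements of $H_p^{n+1}(E)$ are totally separably and totally inseparably $m$-linked for every $m\in\{1,\dots,n\}$.
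\end{enumerate}
\end{thm}

\begin{proof}
Well-order the pairs $(\psi,\tau)$ over $F$ as in Lemma \ref{factor}. Apply the lemma to each in turn, skipping a pair if $\tau$ has become zero and taking unions at limit stages. Repeat the whole process countably many times, and let $E$ be the union. Then (a) holds. Moreover, for $1\leq m\leq n$, every nonzero symbol in $H_p^m(E)$ or $\nu_E(m)$ is a factor of every element of $H_p^{n+1}(E)$. If $H_p^{n+1}(E)\neq0$ then $\nu_E(1)\neq0$, so (b) holds. Since the factors of a nonzero class are nonzero, (c) holds as well.
\end{proof}

This answers Question \ref{QL}, with no linkage hypothesis on the given classes.

\begin{exmpl}
Let $F=\Fp(t_0,\dots,t_n)$. By the degree argument in the proof of Lemma \ref{factor}, the symbols
\[
t_0^i\dlog t_1\wedge\dots\wedge\dlog t_n\qquad(i>0,\ p\nmid i)
\]
are linearly independent over $\Fp$. Over the field $E$ of Theorem \ref{linkage} they remain independent, and they all have the same factors of degree at most $n$. By Theorem \ref{main}, no two of them have the same splitting fields.
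\end{exmpl}

Theorem \ref{kernel} computes the kernel of $F(X_x)$ only in the degree of the symbol. For $p=2$ the kernels in higher degrees are known from \cite{AB}. We leave the corresponding problem for odd $p$ open.

\begin{ques}
Let $xe\in H_p^{n+1}(F)$ be a nonzero symbol and $m\geq1$. Is the kernel of $H_p^{n+m+1}(F)\to H_p^{n+m+1}(F(X_x))$ equal to $xe\wedge\nu_F(m)$?
\end{ques}

\end{document}
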